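\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ti}{\widetilde}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bary}{bar}

\begin{document}

\title[The macroscopic Schoen conjecture up to a constant factor]{The Macroscopic Schoen Conjecture\\ up to a Constant Factor}
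\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a metric on a closed hyperbolic manifold of dimension $n\geq3$ whose volume does not exceed the hyperbolic one. We prove that for every $R>0$ its universal cover contains an $R$-ball with at least $\e_n$ times the volume of a hyperbolic $R$-ball, where $\e_n>0$ depends only on $n$. Guth's macroscopic Schoen conjecture predicts $\e_n=1$. We obtain the conjectured inequality itself at each radius $R\geq1$, provided that the volume of $g$ is below the hyperbolic one by a factor $1+O(1/R)$. The results hold for maps of non-zero degree to any negatively curved locally symmetric manifold. They lead to an asymptotically sharp band width inequality which allows balls of exponentially large volume.
\end{abstract}

\keywords{Macroscopic scalar curvature, volumes of balls, volume entropy, band width inequality}
\subjclass[2020]{53C23}

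\maketitle

\section{Introduction}

The object of this paper is the following function of a Riemannian metric.

\begin{definition}
For a compact connected Riemannian manifold $(M,g)$ and $R>0$, let $v_g(R)$ be the largest volume of an open ball of radius $R$ in the universal cover $(\ti M,\ti g)$.
\end{definition}

We compare $v_g$ with the same function of a \emph{model}. By this we mean a closed connected oriented locally symmetric manifold $(X,g_0)$ of negative curvature and dimension at least three, scaled so that the maximum of its sectional curvature is $-1$. We write $h_0$ for its volume entropy. The main examples are hyperbolic $n$-manifolds, for which $h_0=n-1$. The minimal entropy theorem \cite{BCG95} has the following consequence.

\begin{theorem}[Besson, Courtois, Gallot]\label{thm:bcg}
Let $(X^n,g_0)$ be a model and $g$ a metric on $X$ with $\vol(X,g)<\vol(X,g_0)$. There is a radius $R_0(g)$ such that $v_g(R)>v_{g_0}(R)$ for all $R\geq R_0(g)$.\qed
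\end{theorem}

The theorem gives no control of $R_0(g)$, so it says nothing about any radius fixed in advance. Guth \cite{Gu11} proposed that no restriction on the radius is needed.

\begin{conjecture}[Macroscopic Schoen conjecture]\label{conj}
Let $(X^n,g_0)$ be a closed hyperbolic manifold and $g$ a metric on $X$ with $\vol(X,g)<\vol(X,g_0)$. Then $v_g(R)>v_{g_0}(R)$ for all $R>0$.
\end{conjecture}

We first recall where this conjecture comes from and what is known about it.

\subsection{Macroscopic scalar curvature}

Scalar curvature measures how far the volumes of tiny balls fall short of the Euclidean value $\omega_nR^n$. An upper bound on $v_g(R)$ is therefore viewed as a lower bound on \emph{macroscopic scalar curvature} at scale $R$. In the limit $R\to0$, Conjecture \ref{conj} becomes Schoen's conjecture \cite{Sch89} that the hyperbolic metric has the least volume among all metrics with $Sc\geq-n(n-1)$.

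Its flat counterpart is Gromov's conjecture \cite{Gro86} that $v_g(R)\geq\omega_nR^n$ on closed aspherical manifolds. Guth \cite{Gu11} proved this up to a factor depending on $n$. R\"ade \cite{Rae} used estimates of that kind to bound the width of bands whose balls have very small volume.

For surfaces, Conjecture \ref{conj} was recently proved by Chodosh and Vikman \cite{CV26} by means of uniformization, after partial results of Karam \cite{Kar15}. In higher dimensions, the earlier comparisons at prescribed radii assume that the volume of $g$ is very small.
\begin{itemize}
\item Guth \cite{Gu11} treated $R=1$ when $\vol(X,g)\leq\delta_n\vol(X,g_0)$, for a small constant $\delta_n$. Related bounds on the simplicial volume are due to Braun and Sauer \cite{BS21} and Alpert \cite{Alp}.
\item Balacheff and Karam \cite{BK19} treated all $R\geq1$ under a hypothesis of the same form, if $g$ is negatively curved.
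\item Sabourau \cite{Sab22} obtained a comparison at all scales under an absolute smallness assumption on the volume.
\item Zhang \cite{Zh26} treated all $R\geq1$ and all metrics with $\vol(X,g)\leq\delta_n\vol(X,g_0)$.
\end{itemize}
Under the hypothesis of Conjecture \ref{conj}, rescaling Zhang's theorem gives only $v_g(R)\gtrsim e^{cR}$ with a small exponent $c=c(n)$. This misses the conjectured bound by a factor that is exponential in $R$.

\subsection{Main results}

We show that the loss is bounded, uniformly in the radius, the metric and the manifold. In the next three statements $(X^n,g_0)$ is a model, $(M^n,g)$ is a closed connected oriented Riemannian manifold and $f:M\to X$ is continuous.

\begin{theorem}\label{thm:A}
For each $n\geq3$ there is a constant $\e_n>0$ with the following property. If $\vol(M,g)\leq|\deg f|\vol(X,g_0)$, then
\[
v_g(R)\geq\e_n\,v_{g_0}(R)\qquad\text{for all }R>0 .
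\]
\end{theorem}

The volume hypothesis is optimal, since $v_{t^2g_0}(R)/v_{g_0}(R)\to0$ as $R\to\infty$ for every $t>1$. A slightly stronger hypothesis removes the constant.

\begin{theorem}\label{thm:B}
For each $n\geq3$ there is a constant $C_n$ with the following property. If $R\geq1$ and
\[
\vol(M,g)\leq\Big(1+\frac{C_n}{R}\Big)^{-n}|\deg f|\vol(X,g_0),
\]
then $v_g(R)>v_{g_0}(R)$.
\end{theorem}

Thus the radius in Theorem \ref{thm:bcg} can be chosen to depend only on $n$ and the ratio of the two volumes. The factor in Theorem \ref{thm:B} tends to the conjectured value $1$ as $R\to\infty$, and its value at $R=1$ recovers the hyperbolic comparison of \cite{Zh26}.

Theorem \ref{thm:A} also extends the elementary upper bound for the systole of a hyperbolic manifold to arbitrary metrics, with only an additive loss. Gromov \cite[6.4]{Gro83} proved a bound of this type with a larger coefficient; for surfaces see \cite{KS05}.

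\begin{corollary}\label{cor:sys}
If $\vol(M,g)\leq|\deg f|\vol(X,g_0)$, then
\[
\sys(M,g)\leq\frac{2}{h_0}\log\big(1+\vol(M,g)\big)+C_n',
\]
where $C'_n$ depends only on $n$.
\end{corollary}

Our last result concerns a band $V=X\times[0,1]$, whose \emph{width} is the distance between its two boundary components. In contrast to \cite{Rae}, its balls may grow as fast as those of the model.

\begin{theorem}\label{thm:band}
For each $n\geq4$ there is a constant $\e'_n>0$ with the following property. Let $(X^{n-1},g_0)$ be a model, $g$ a metric on $V=X\times[0,1]$ and $R\geq2$. If $v_g(R)\leq\e'_n\,v_{g_0}(R)$, then
\[
\wid(V,g)\leq\max\Big\{2R,\ \frac{\vol(V,g)}{\vol(X,g_0)}\Big\}.
\]
\end{theorem}

The second term is asymptotically sharp as $R\to\infty$ (Example \ref{ex}).

\begin{remark}
We do not prove Conjecture \ref{conj} in full. Our constant $\e_n$ is far smaller than $1$, so nothing follows about scalar curvature in the limit $R\to0$. For $R\geq1$, the metrics left open are those whose volume is within a factor $(1+C_n/R)^n$ of the hyperbolic volume.
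\end{remark}

The proof has two steps. In Section \ref{sec:surgery} we replace $M$ by a homologous cycle, of no larger volume, which avoids the places where small balls of $M$ have very little volume. In Section \ref{sec:bar} we map this cycle to $X$ by a barycenter map that only looks at distance $R$. Its kernel is chosen so that the Jacobian is controlled by the volumes of just two concentric balls, whatever happens at the radii in between.

The barycenter method is that of \cite{BCG95}. The idea of smoothing a non-collapsed cycle goes back to \cite[6.4]{Gro83}, and our surgery localizes the decomposition argument of Wenger \cite{Wen05}.

\section{Cycles and barycenters}

\subsection{Currents in a normed space}\label{sec:currents}

Let $E=\R^N$ with the supremum norm, and let $Q_t(z)$ be the closed ball of radius $t$ around $z\in E$. For an integer rectifiable $k$-current $T$ with multiplicity $m$, carried by a set $\Sigma$, put $\|T\|=|m|\,\mathcal H^k\res\Sigma$ and $\mass(T)=\|T\|(E)$. Here $\mathcal H^k$ is the Hausdorff measure of the supremum norm. This mass does not increase under $1$-Lipschitz maps. It agrees with the mass of Ambrosio and Kirchheim up to a factor depending only on $k$ \cite[Section 9]{AK00}.

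We need three standard facts. The important point is that the constant does not depend on $N$.

\begin{lemma}\label{lem:facts}
For each $n\geq2$ there is a constant $\gamma=\gamma(n)$ such that the following statements hold.
\begin{enumerate}[\rm(a)]
\item If $T$ is an integral $n$-cycle in $E$, then $T\res Q_t(z)$ is an integral current for almost every $t$, and
$\int_0^b\mass\big(\p(T\res Q_t(z))\big)\,dt\leq\gamma\,\|T\|(Q_b(z))$.
\item Every integral $(n-1)$-cycle $Z$ supported in a ball $Q$ bounds an integral current $S$ supported in $Q$ with $\mass(S)\leq\gamma\,\mass(Z)^{n/(n-1)}$.
\item If $S$ is an integer rectifiable $n$-current, then $\lim_{t\to0}t^{-n}\|S\|(Q_t(z))\geq\omega_n$ for $\|S\|$-almost every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the slicing theorem \cite[Section 5]{AK00}, and (c) is Kirchheim's density theorem \cite{Kir94}. Without the condition on the support, (b) is Gromov's isoperimetric inequality \cite{Gro83}, in the form proved in \cite{AK00,Wen05}. To obtain that condition, push the filling forward by the $1$-Lipschitz retraction onto the cube $Q$ that truncates each coordinate.
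\end{proof}

\subsection{Removing the thin part}\label{sec:surgery}

Let $(M^n,g)$ be closed and oriented, let $\iota:M\to E$ be $1$-Lipschitz, and fix $r>0$. Denote by $U$ the open $\frac r2$-neighborhood of $\iota(M)$, and put $\mu_0=\iota_*\vol$. The constant $\eta_n>0$ in the next definition depends only on $n$ and is chosen in the proof of Proposition \ref{prop:surgery}.

\begin{definition}
A point $z\in E$ is \emph{thin} if $\mu_0(Q_r(z))<\eta_nr^n$, and \emph{thick} otherwise.
\end{definition}

The thin points form an open set. We will cut pieces out of $M$ and replace them by fillings. The fillings are not Riemannian, so we charge them with an extra factor. For a Borel set $A\subset M$ and an integer rectifiable $n$-current $S$ compactly supported in $U$, put
\[
T(A,S)=\iota_*[A]+S,\qquad \mu(A,S)=\iota_*(\vol\res A)+n^{n/2}\|S\| .
\]
Then $\|T(A,S)\|\leq\mu(A,S)$. Moreover
\begin{equation}\label{eq:density}
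\liminf_{t\to0}\,t^{-n}\mu(A,S)(Q_t(z))\geq\omega_n\quad\text{for $\mu(A,S)$-almost every }z .
\end{equation}
For the second summand of $\mu(A,S)$ this is Lemma \ref{lem:facts}(c). For the first it holds at the image of every density point of $A$, because $\iota$ is $1$-Lipschitz.

\begin{proposition}\label{prop:surgery}
For every $\delta>0$ there is a pair $(A,S)$ such that $T=T(A,S)$ is a cycle and, with $\mu=\mu(A,S)$:
\begin{enumerate}[\rm(i)]
\item $\Phi_*T(\omega)=(\Phi\circ\iota)_*[M](\omega)$ for every Lipschitz map $\Phi$ from $U$ to a closed Riemannian $n$-manifold and every smooth $n$-form $\omega$ on that manifold;
\item $\mu(E)\leq\vol(M,g)$;
\item the set of thin points has $\mu$-measure at most $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling we may take $r=1$. Choose $\kappa=\kappa(n)\in(0,\omega_n)$ so small that
\begin{equation}\label{eq:kappa}
n^{n/2}\gamma\,(2^n\gamma\kappa)^{n/(n-1)}\leq\kappa/2 .
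\end{equation}
Put
\[
\theta=\frac{2\cdot10^n+1}{2\cdot10^n+2},\qquad s_k=\Big(\frac{\theta^k\eta_n}{\kappa}\Big)^{1/n},\qquad \rho_0=1,\qquad\rho_{k+1}=\rho_k-12s_k .
\]
We fix $\eta_n$ so small that $12\sum_{k\geq0}s_k\leq\frac12$. Then $\rho_k\geq\frac12$ for all $k$.

Starting from $(A_0,S_0)=(M,0)$, we construct pairs $(A_k,S_k)$, with currents $T_k$ and measures $\mu_k$, such that:
\begin{itemize}
\item $T_k$ is a cycle, and (i) and (ii) hold;
\item $\spt\mu_k$ lies within distance $2\sum_{j<k}s_j$ of $\iota(M)$;
\item for every thin point $z$,
\begin{equation}\label{eq:decay}
\mu_k(Q_{\rho_k}(z))\leq\theta^k\eta_n=\kappa s_k^n .
\end{equation}
\end{itemize}
The word ``thin'' always refers to the original measure $\mu_0$. For $k=0$ all three conditions are clear. Suppose that they hold for some $k$.

\emph{Choice of balls.} Let $W$ be the set of points $x$ that satisfy the density bound \eqref{eq:density} for $\mu_k$ and lie in $Q_{\rho_{k+1}}(z)$ for some thin $z$. For $x\in W$ define
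\[
\tau=\sup\{t\in(0,10s_k]:\ \mu_k(Q_t(x))\geq\kappa t^n\}.
\]
We have $\tau>0$ because $\kappa<\omega_n$. We have $\tau\leq s_k$ by \eqref{eq:decay}, because $Q_{10s_k}(x)\subset Q_{\rho_k}(z)$. Consequently
\[
\mu_k(Q_\tau(x))\geq\kappa\tau^n,\qquad \mu_k(Q_t(x))<\kappa t^n\quad\text{for }\tau<t\leq10\tau .
\]
By Lemma \ref{lem:facts}(a) there is a radius $t\in(\tau,2\tau)$ such that, for $Q_x=Q_t(x)$, the current $T_k\res Q_x$ is integral and its boundary has mass at most $2^n\gamma\kappa\tau^{n-1}$. Lemma \ref{lem:facts}(b) gives an integral current $P_x$ in $Q_x$ with the same boundary. By \eqref{eq:kappa} and the choice of $\tau$,
\begin{equation}\label{eq:ball}
n^{n/2}\mass(P_x)\leq\tfrac12\mu_k(Q_x),\qquad \mu_k(5Q_x)\leq10^n\mu_k(Q_x),
\end{equation}
where $5Q_x=Q_{5t}(x)$. The ball $Q_x$ has radius at most $2s_k$ and is centered on $\spt\mu_k$, so it lies in $U$.

\emph{The surgery.} The Vitali covering lemma selects countably many disjoint balls $Q^i$ among the $Q_x$ such that the balls $5Q^i$ cover $W$. Let $P^i$ be the corresponding fillings and $O=\bigcup_iQ^i$. Define
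\[
A_{k+1}=A_k\setminus\iota^{-1}(O),\qquad S_{k+1}=S_k\res(E\setminus O)+\sum_iP^i .
\]
Then $T_k-T_{k+1}=\sum_i(T_k\res Q^i-P^i)$, and the sum converges in mass. Each summand is a cycle in a convex subset of $U$, so it is a boundary in $U$. Hence $T_{k+1}$ is a cycle and satisfies (i). Furthermore
\begin{equation}\label{eq:newmu}
\mu_{k+1}\leq\mu_k\res(E\setminus O)+n^{n/2}\sum_i\|P^i\| .
\end{equation}
Together with \eqref{eq:ball} this gives (ii) and the condition on the support.

\emph{Decay.} Fix a thin point $z$ and write $Q'=Q_{\rho_{k+1}}(z)$ and $Q''=Q_{\rho_k}(z)$. Let $I$ be the set of indices for which $5Q^i$ meets $Q'$, and put $\sigma=\sum_{i\in I}\mu_k(Q^i)$. Since the radii are at most $2s_k$, we have $Q^i\subset Q''$ for $i\in I$. The balls $Q^i$ with $i\notin I$ miss $Q'$. Thus \eqref{eq:ball} and \eqref{eq:newmu} yield
\[
\mu_{k+1}(Q')\leq\big(\mu_k(Q'')-\sigma\big)+\tfrac12\sigma .
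\]
On the other hand, the balls $5Q^i$ with $i\in I$ cover $\mu_k$-almost all of $Q'$. Therefore
\[
\mu_{k+1}(Q')\leq\mu_k(Q')+\tfrac12\sigma\leq\big(10^n+\tfrac12\big)\sigma .
\]
Eliminating $\sigma$ from these two inequalities gives $\mu_{k+1}(Q')\leq\theta\,\mu_k(Q'')$. This is \eqref{eq:decay} for $k+1$, and the induction is complete.

Finally, the thin points of the bounded set $U$ are covered by finitely many balls $Q_{1/2}(z)$ with thin centers, and this cover does not depend on $k$. By \eqref{eq:decay}, the pair $(A_k,S_k)$ satisfies (iii) when $k$ is large.
\end{proof}

\begin{remark}
The proof never compares the volumes of two balls of fixed different radii. This is essential, because an upper bound on $v_g(R)$ gives no doubling property.
\end{remark}

\subsection{A barycenter map of finite range}\label{sec:bar}

Let $(X^n,g_0)$ be a model. Write $b_\xi$ for the Busemann function of a point $\xi\in\p\ti X$ and $\nu_p$ for the visual probability measure seen from $p\in\ti X$. The measures $\nu_p$ and $\nu_q$ are equivalent, with density at most $e^{h_0d(p,q)}$.

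We use the following result of Besson, Courtois and Gallot \cite[Appendices A and B]{BCG95}. For the Cayley hyperbolic plane see Ruan \cite{Ru24}.

\begin{lemma}\label{lem:bcg}
Let $\sigma$ be a probability measure on $\p\ti X$ equivalent to the visual measures. The function $w\mapsto\int b_\xi(w)\,d\sigma(\xi)$ is proper and has positive definite Hessian. Its minimum point $\bary(\sigma)$ is equivariant under isometries. At this point the bilinear forms
\[
H=\int db_\xi\otimes db_\xi\,d\sigma(\xi),\qquad K=\int\nabla^2b_\xi\,d\sigma(\xi)
\]
satisfy $\sqrt{\det H}\leq(\sqrt n/h_0)^n\det K$.\qed
\end{lemma}

For the rest of this section, $(M^n,g)$ is closed, connected and oriented, and $f:M\to X$ is continuous. We fix numbers $h>0$ and $0<2r<R$ and make two assumptions.
\begin{enumerate}[(H1)]
\item Every loop in $M$ of length at most $10R$ is mapped by $f$ to a contractible loop.
\item Every open $R$-ball in $M$ has volume at most $\eta_nr^n\cosh^2\big(\frac h2(R-2r)\big)$.
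\end{enumerate}
Choose an $\frac r8$-dense set $x_1,\dots,x_N$ in $M$ and put $\iota(x)=(d(x,x_j))_j\in E$. Then
\begin{equation}\label{eq:iota}
d(x,y)-\tfrac r4\leq\|\iota(x)-\iota(y)\|\leq d(x,y).
\end{equation}
The set $U$ and the notions of thin and thick points are those of Section \ref{sec:surgery}. Our kernel is
\[
u(t)=\begin{cases}\sinh\big(\frac h2(R-2r)\big),&0\leq t\leq r,\\[2pt]
\sinh\big(\frac h2(R-r-t)\big),&r\leq t\leq R-r,\\[2pt]
0,&t\geq R-r.\end{cases}
\]
We set $u'=0$ at the two corners. For $z\in U$ and $y\in M$ write
\[
d_y(z)=\|z-\iota(y)\|,\qquad Z(z)=\int_Mu(d_y(z))^2\,d\vol(y).
\]
Given $z\in U$, choose $x\in M$ with $\|z-\iota(x)\|<\frac r2$. By \eqref{eq:iota},
\begin{equation}\label{eq:range}
B_{r/2}(x)\subset\{y:d_y(z)\leq r\}\subset\{y:d_y(z)<R-r\}\subset B_R(x).
\end{equation}
In particular $Z$ has a positive lower bound on $U$.

\begin{lemma}\label{lem:energy}
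At every thick point $z\in U$ we have $4\int_Mu'(d_y(z))^2\,d\vol(y)\leq h^2Z(z)$.
\end{lemma}

\begin{proof}
Let $m$ and $m'$ be the volumes of the two middle sets in \eqref{eq:range}, in this order. On the interval $(r,R-r)$ the kernel satisfies $4u'^2=h^2(u^2+1)$, and elsewhere $u'=0$. Hence
\begin{align*}
4\int_Mu'(d_y(z))^2\,d\vol(y)&=h^2\big(Z(z)-u(0)^2m+m'-m\big)\\
&=h^2\Big(Z(z)+m'-m\cosh^2\big(\tfrac h2(R-2r)\big)\Big).
\end{align*}
As $z$ is thick, $m\geq\eta_nr^n$. So (H2) and \eqref{eq:range} give $m'\leq m\cosh^2\big(\frac h2(R-2r)\big)$.
\end{proof}

We now define a map $\Phi:U\to X$. Every loop in $B_{4R}(x)$ based at $x$ is homotopic to a product of loops of length less than $10R$. By (H1), the restriction of $f$ to this ball therefore has a lift $\ti f$ to $\ti X$. Put
\[
\sigma_z=\frac1{Z(z)}\int_Mu(d_y(z))^2\,\nu_{\ti f(y)}\,d\vol(y),
\]
and let $\Phi(z)$ be the projection of $\bary(\sigma_z)$ to $X$.

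By \eqref{eq:iota} and \eqref{eq:range}, a different choice of $x$ or of $\ti f$ changes $\sigma_z$ only by a deck transformation. So $\Phi$ is well defined. For the same reason a single lift can be used on all of $U\cap Q_r(z)$.

\begin{lemma}\label{lem:jac}
The map $\Phi$ is Lipschitz, and $\Phi\circ\iota$ is homotopic to $f$. Let $\phi:\Omega\to U$ be a Lipschitz map on an open set $\Omega\subset\R^n$. For almost every $t\in\Omega$ such that $\phi(t)$ is thick, and for every inner product $G$ on $\R^n$ with $\|d\phi_t(v)\|\leq|v|_G$ for all $v$, we have
\[
\big|\det d(\Phi\circ\phi)_t\big|\leq(h/h_0)^n .
\]
The determinant is taken with respect to $G$ and $g_0$.
\end{lemma}

\begin{proof}
The constants in this paragraph may depend on all the data, but not on $z$. The density of $\sigma_z$ with respect to $\nu_{\ti f(x)}$ is bounded above and away from zero. Hence $\bary(\sigma_z)$ stays within bounded distance of $\ti f(x)$, and the Hessians in Lemma \ref{lem:bcg} are uniformly positive definite. Since $z\mapsto\sigma_z$ is Lipschitz in total variation on $U\cap Q_r(z)$, and $X$ is compact, $\Phi$ is Lipschitz. The geodesics from $\ti f(x)$ to $\bary(\sigma_{\iota(x)})$ project to a homotopy from $f$ to $\Phi\circ\iota$.

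Put $u_y=u\circ d_y\circ\phi$ and $w(t)=\bary(\sigma_{\phi(t)})$. By the theorems of Rademacher and Fubini, for almost every $t$ the maps $\phi$ and $w$ are differentiable at $t$, and so is $u_y$ for almost every $y$. Fix such a $t$ for which $z=\phi(t)$ is thick. The functions $d_y$ are $1$-Lipschitz, so
\[
|du_y|_G\leq|u'(d_y(z))| .
\]
This also holds when $d_y(z)$ is a corner of $u$, since $u_y$ then has an extremum at $t$. By Lemma \ref{lem:energy}, the bilinear form
\[
I=\frac4{Z(z)}\int_Mdu_y\otimes du_y\,d\vol(y)
\]
has $\tr_GI\leq h^2$. Thus $\det I\leq(h^2/n)^n$.

The barycenter is characterized by the equation $\iint u_y^2\,db_\xi(w)\,d\nu_{\ti f(y)}(\xi)\,d\vol(y)=0$. We differentiate it at $t$, using dominated convergence, and obtain
\[
K\,dw=-\alpha,\qquad\alpha=\frac2{Z(z)}\iint u_y\,db_\xi\otimes du_y\,d\nu_{\ti f(y)}(\xi)\,d\vol(y).
\]
Here $K$, and $H$ below, are the forms of Lemma \ref{lem:bcg} for $\sigma_z$. In orthonormal bases,
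\[
\begin{pmatrix}H&\alpha\\ \alpha^T&I\end{pmatrix}
\]
is the Gram matrix of the components of $u_y\,db_\xi$ and $2\,du_y$ with respect to the measure $Z(z)^{-1}d\nu_{\ti f(y)}\,d\vol$. It is positive semidefinite, so $(\det\alpha)^2\leq\det H\det I$. By Lemma \ref{lem:bcg},
\[
|\det dw|\leq\frac{\sqrt{\det H}}{\det K}\sqrt{\det I}\leq\Big(\frac{\sqrt n}{h_0}\Big)^n\Big(\frac h{\sqrt n}\Big)^n=\Big(\frac h{h_0}\Big)^n.\qedhere
\]
\end{proof}

The two constructions combine as follows.

\begin{proposition}\label{prop:core}
Under the assumptions {\rm(H1)} and {\rm(H2)},
\[
|\deg f|\vol(X,g_0)\leq(h/h_0)^n\vol(M,g).
\]
\end{proposition}

\begin{proof}
Let $\omega$ be the volume form of $X$ and $L$ a Lipschitz constant of $\Phi$. Given $\delta>0$, take $(A,S)$, $T$ and $\mu$ from Proposition \ref{prop:surgery}. By (i) and Lemma \ref{lem:jac},
\[
\deg f\cdot\vol(X,g_0)=\Phi_*T(\omega)=\int_A(\Phi\circ\iota)^*\omega+\Phi_*S(\omega).
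\]
We bound the two integrands at thick points.

On $A$ we apply Lemma \ref{lem:jac} to $\iota$ in local coordinates, with $G=g$. This bounds the integrand by $(h/h_0)^n\,d\vol$.

The current $S$ is carried by countably many $C^1$ submanifolds of $U$. By John's theorem, each tangent plane has an inner product $G$ with $\|v\|\leq|v|_G\leq\sqrt n\,\|v\|$. Its volume element is at most $n^{n/2}\mathcal H^n$. So Lemma \ref{lem:jac} bounds the integrand by $(h/h_0)^nn^{n/2}\,d\|S\|$.

At thin points the same bounds hold with $L^n$ in place of $(h/h_0)^n$. Using (ii) and (iii) we conclude that
\[
|\deg f|\vol(X,g_0)\leq(h/h_0)^n\vol(M,g)+L^n\delta .
\]
The map $\Phi$ does not depend on $\delta$, so we may let $\delta\to0$.
\end{proof}

\section{Proof of the main results}

Assumption (H1) can always be arranged in a finite cover.

\begin{lemma}\label{lem:cover}
Let $(M,g)$ be compact and connected, $f:M\to X$ a continuous map to a model, and $R>0$. There is a finite connected Riemannian covering $p:M'\to M$ such that $f\circ p$ satisfies {\rm(H1)}. All $R$-balls in $M'$ have volume at most $v_g(R)$.
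\end{lemma}

\begin{proof}
The loops of length at most $10R$ in $M$ represent finitely many conjugacy classes. The group $\pi_1(X)$ is finitely generated and linear, hence residually finite by Malcev's theorem. So it has a normal subgroup $\Gamma'$ of finite index that contains no non-trivial element of the images of these classes. Take the cover that corresponds to $f_*^{-1}(\Gamma')$. Every ball in $M'$ is the image of a ball of the same radius in $\ti M$, which gives the volume bound.
\end{proof}

We first prove a scale-invariant inequality, from which the results on closed manifolds follow.

\begin{theorem}\label{thm:master}
Let $f:(M^n,g)\to(X^n,g_0)$ be a map of non-zero degree from a closed connected oriented manifold to a model, and put
\[
\lambda=\Big(\frac{|\deg f|\vol(X,g_0)}{\vol(M,g)}\Big)^{1/n}.
\]
Then for all $0<2r<R$,
\[
v_g(R)\geq\eta_nr^n\cosh^2\Big(\frac{\lambda h_0}2(R-2r)\Big).
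\]
\end{theorem}

\begin{proof}
If the inequality fails, then $v_g(R)\leq\eta_nr^n\cosh^2\big(\frac h2(R-2r)\big)$ for some $0<h<\lambda h_0$. The cover of Lemma \ref{lem:cover} then satisfies (H1) and (H2). Passing to it multiplies the degree and the volume by the same number, so $\lambda$ is unchanged. Proposition \ref{prop:core} gives $\lambda\leq h/h_0$, a contradiction.
\end{proof}

In each dimension $n$ there are finitely many possibilities for $\ti X$, and all have $2\leq h_0\leq2n$. The explicit formulas for the volumes of their balls provide a constant $c_n\geq1$ with
\begin{equation}\label{eq:model}
v_{g_0}(R)\leq c_nR^n\quad(R\leq1),\qquad c_n^{-1}e^{h_0R}\leq v_{g_0}(R)\leq c_ne^{h_0R}\quad(R\geq1).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
In both theorems $\lambda\geq1$. Put $\e_n=\eta_n4^{-n-1}e^{-n}c_n^{-1}$.

For $R\leq1$, Theorem \ref{thm:master} with $r=R/4$ gives $v_g(R)\geq\eta_n4^{-n}R^n\geq\e_nv_{g_0}(R)$.

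For $R\geq1$ we take $r=\frac14$. Since $\cosh^2(t/2)\geq e^t/4$ and
\[
\lambda h_0\big(R-\tfrac12\big)\geq h_0R-n+(\lambda-1)R,
\]
Theorem \ref{thm:master} and \eqref{eq:model} give
\[
v_g(R)\geq\e_n\,e^{(\lambda-1)R}\,v_{g_0}(R).
\]
This proves Theorem \ref{thm:A}. It also proves Theorem \ref{thm:B} with $C_n=1+|\log\e_n|$, since the hypothesis there says that $(\lambda-1)R\geq C_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sys}]
Put $R=\frac12\sys(M,g)$. We may assume that $R\geq1$. Open $R$-balls in $\ti M$ project injectively to $M$. Hence $\vol(M,g)\geq v_g(R)\geq\e_nc_n^{-1}e^{h_0R}$ by Theorem \ref{thm:A} and \eqref{eq:model}. Now take logarithms.
\end{proof}

For bands we apply Proposition \ref{prop:core} to a separating hypersurface of almost least area. That such a hypersurface inherits bounds on the volumes of balls is an observation of Guth \cite{Gu10}, developed further by Papasoglu \cite{Pap20}.

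\begin{proof}[Proof of Theorem \ref{thm:band}]
Write $\ell=\wid(V,g)$ and assume that $\ell>2R$. Apply Lemma \ref{lem:cover} to the projection $V\to X$, and let $V'\to V$ be the resulting cover, of degree $k$. It is a band of the same width. We denote its boundary components by $\p_-$ and $\p_+$.

Call a smooth closed hypersurface $\Sigma$ in the interior of $V'$ \emph{separating} if $\Sigma\cup\p_-$ bounds a compact domain. Such a hypersurface is oriented and projects to $X$ with degree $\pm k$. Let $a$ be the infimum of the areas of separating hypersurfaces. The coarea formula, applied to smooth approximations of the distance to $\p_-$, gives
\begin{equation}\label{eq:coarea}
a\,\ell\leq\vol(V')=k\vol(V,g).
\end{equation}
It remains to show that $a\geq k\vol(X,g_0)$.

Let $\delta>0$ be small. Choose a separating hypersurface $\Sigma$ of area less than $a+\delta$, and let $D$ be the domain it bounds. We claim that for every $x\in\Sigma$,
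\begin{equation}\label{eq:stable}
\area\big(\Sigma\cap B_{R-1}(x)\big)\leq2v_g(R).
\end{equation}
Take a smooth function $\psi$ on $V'$ with $|\psi-d(x,\cdot)|<\delta$ and $|\nabla\psi|\leq1+\delta$. By the coarea formula and Sard's theorem, there is a regular value $t\in(R-1+\delta,R-\delta)$ whose level set is transverse to $\Sigma$ and has area at most $\frac{1+\delta}{1-2\delta}v_g(R)$.

Since $\ell>2R$, the ball $B_R(x)$ misses one of the two boundary components. If it misses $\p_+$, replace $D$ by $D\cup\{\psi\leq t\}$. Otherwise replace $D$ by $D\setminus\{\psi<t\}$. In both cases, rounding off the corners produces a separating hypersurface. Therefore
\[
a\leq\area(\Sigma)-\area\big(\Sigma\cap B_{R-1}(x)\big)+\tfrac{1+\delta}{1-2\delta}\,v_g(R),
\]
which implies \eqref{eq:stable} for small $\delta$.

The intrinsic $(R-1)$-balls of $\Sigma$ lie in the corresponding balls of $V'$. By \eqref{eq:stable} and \eqref{eq:model}, their area is at most $2\e_n'c_{n-1}e^{h_0R}$. For a suitable choice of $\e'_n$, depending only on $n$, this is at most
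\[
\eta_{n-1}4^{-(n-1)}\cosh^2\big(\tfrac{h_0}2(R-\tfrac32)\big).
\]
Thus each component of $\Sigma$ satisfies (H1) and (H2) in dimension $n-1$, with radius $R-1$ and with $r=\frac14$ and $h=h_0$. Summing Proposition \ref{prop:core} over the components gives
\[
k\vol(X,g_0)\leq\area(\Sigma)<a+\delta .
\]
Let $\delta\to0$ and use \eqref{eq:coarea}.
\end{proof}

\begin{example}\label{ex}
Consider the product metric $g=t^2g_0+\ell^2ds^2$ on $X^{n-1}\times[0,1]$. It satisfies $v_g(R)\leq2R\,t^{n-1}v_{g_0}(R/t)$. By \eqref{eq:model}, the hypothesis of Theorem \ref{thm:band} holds for all large $R$ and all $\ell$ if we take $t=1+\frac{\log R}{R}$. The width of this band is
\[
\ell=t^{-(n-1)}\,\frac{\vol(V,g)}{\vol(X,g_0)} ,
\]
and $t\to1$ as $R\to\infty$. So the coefficient $1$ in front of the volume ratio in Theorem \ref{thm:band} cannot be replaced by any smaller constant.
\end{example}

\end{document}
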